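\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,textwidth=5.9in,textheight=8.8in,centering]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Pone}{\mathbf{P}^{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\GL}{\operatorname{GL}}

\title{Rational points over non-archimedean analytic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
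\begin{abstract}
We prove the theorem of Graber, Harris and Starr for affinoid curves.
Over a complete algebraically closed non-archimedean field, every smooth
projective separably rationally connected variety over the field of
meromorphic functions on such a curve has a rational point. There is no
condition on the reduction or on the characteristic. In characteristic
zero these fields are therefore \(C_1\). The proof passes from polynomial
to analytic coefficients by gluing local points along combs of conjugate
rational curves. It also applies to \(k((x,y))\) for an arbitrary field
\(k\). If \(k\) is \(C_i\), of characteristic zero or greater than \(d\),
then every nonsingular form of degree \(d\) in more than \(d^{i+2}\)
variables over \(k((x,y))\) has a nontrivial zero.
\end{abstract}
\maketitle

\section{Introduction}

Graber, Harris and Starr proved that a smooth projective rationally
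connected variety over the function field of a complex curve has a rational
point \cite{GHS}. De Jong and Starr obtained the same conclusion for
separably rationally connected varieties over any algebraically closed
ground field \cite{dJS}. These geometric forms of Tsen's theorem are the
function field case of the \(C_1\) conjecture of Lang, Manin and Koll\'ar,
surveyed in \cite{Esnault}. For the field of meromorphic functions on an
affinoid curve, such as the fraction field of \(\C_p\langle y\rangle\), one
has to ask both whether these varieties have points and whether the field
is \(C_1\). The following theorem answers the first question in every
characteristic and the second in characteristic zero.

\begin{theorem}\label{thm:main}
Let \(L\) be a complete algebraically closed non-archimedean field, and let
\(M\) be the field of meromorphic functions on an integral strictly
\(L\)-affinoid curve. Every smooth projective separably rationally
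connected variety over \(M\) has an \(M\)-point. If \(L\) has
characteristic zero, then \(M\) is a \(C_1\) field.
\end{theorem}

The absolute value of a complete non-archimedean field is always assumed
nontrivial. Separable rational connectedness is understood geometrically.
A field is \(C_i\) if every form over it of degree \(d\geq1\) in more than
\(d^i\) variables has a nontrivial zero. We write \(L\langle y\rangle\) for
the Tate algebra and \(k((x,y))\) for the fraction field of \(k[[x,y]]\).
Theorem~\ref{thm:main} is deduced from a transfer statement in which the
ground field need not be algebraically closed.

\begin{theorem}\label{thm:transfer}
Let \(k\subset F\subset K\) be one of the following triples of fields.
\begin{enumerate}
\item[(i)] \(k=L\) is a complete non-archimedean field, \(F=L(y)\), and
\(K=\Frac L\langle y\rangle\).
\item[(ii)] \(k\) is any field, \(F=k((x))(y)\), and \(K=k((x,y))\).
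\end{enumerate}
Let \(S\) be an open subscheme of an affine space over \(k\), and let
\(\cX\to S\) be a smooth projective morphism with separably rationally
connected fibers. If \(\cX(F)\to S(F)\) is surjective, then
\(\cX(K)\to S(K)\) is surjective.
\end{theorem}

A point of \(S(K)\) can be approximated by polynomial points, and the
fibers over these have rational points by hypothesis. Hensel's lemma over
\(K\) does not finish the argument, because its radius depends on the
rational point, which changes with the approximation. We apply it instead
at each point of the Berkovich disc, where the radius depends only on the
family (Lemma~\ref{lem:uniform}). The resulting local points are joined by
very free curves on overlaps. Proposition~\ref{prop:glue} shows that this
is enough to glue them. On each side of an overlap we attach the joining
curve together with its Galois conjugates, and we smooth the two combs so
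that they meet.

Combs with conjugate teeth were introduced by Koll\'ar to construct
rational curves over local fields \cite{KollarLocal}.
Lemma~\ref{lem:link} is his, and Lemma~\ref{lem:uniform} is a uniform
variant of his specialization theorem for \(R\)-equivalence
\cite[Theorem~2]{KollarSpec}. The successive approximation in
Section~\ref{sec:glue} follows the field patching of Harbater, Hartmann and
Krashen \cite{HHK}, and the use of overlaps at points of type three is due
to Mehmeti \cite{Mehmeti}. In those two papers the local points are moved
by a rational linear algebraic group. Here they are moved along very free
curves.

The earlier results over affinoid curves that we know concern varieties
with such a group action. Mehmeti's local--global principle covers quadrics
and gives bounds for the \(u\)-invariant \cite{Mehmeti}. Vanishing of
Galois cohomology does not suffice for Theorem~\ref{thm:main}, since
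Colliot-Th\'el\`ene and Madore found del Pezzo surfaces without points over
fields of cohomological dimension one \cite{CTM}. Bruneaux and Scavia
smooth combs on relative curves over a henselian ring when the reduction is
generically smooth and separably rationally connected
\cite[Theorem~5.4]{BS}. We make no assumption on the reduction. For
holomorphic sections of smooth rationally connected families over \(\C\),
see Du, Guo and Xie \cite{DGX}.

Sections~\ref{sec:combs}--\ref{sec:proof} prove
Theorem~\ref{thm:transfer}. Section~\ref{sec:apps} derives
Theorem~\ref{thm:main} and applies the transfer to the question whether
\(k((x,y))\) is \(C_{i+2}\) when \(k\) is \(C_i\).
Corollary~\ref{cor:forms} gives the expected bound for nonsingular forms,
including over \(\mathbf F_q((x,y))\), and Corollary~\ref{cor:cubic} gives
it for all cubic forms in characteristic zero. We do not treat singular
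forms of higher degree in that question.

\section{Combs and uniform linking}\label{sec:combs}

Let \(X\) be a smooth projective separably rationally connected variety of
positive dimension over a field \(H\). A morphism
\(\varphi\colon\Pone\to X\) is very free if
\(H^1(\Pone,\varphi^*T_X(-2))=0\). Over an algebraic closure, every point
of \(X\) lies on a very free curve \cite[IV.3.9]{KollarBook}. Evaluation at
two distinct points of \(\Pone\) is a smooth morphism from the scheme of
very free maps to \(X\times X\), and this also holds in smooth families
\cite[II.1.7]{KollarBook}. We say that \(z,z'\in X(H)\) are \emph{linked
over \(H\)} if there is a very free \(H\)-morphism \(\varphi\) with
\(\varphi(\infty)=z\) and \(\varphi(0)=z'\).

Let \(z\in X(H)\), and let \(Z\subset\A^1_H\) be a nonempty finite \'etale
closed subscheme. Suppose that \(\varphi\colon\Pone_Z\to X\) is very free
on each geometric component and takes the value \(z\) at \(\infty\). Let
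\(\cC\to\A^1\) be the blowup of \(\Pone\times\A^1\) along \(Z\times\{0\}\),
with coordinates \(w\) on \(\Pone\) and \(\lambda\) on \(\A^1\). The fiber
\(\cC_0\) consists of a handle \(\Pone\) and one tooth for each geometric
point \(\theta\) of \(Z\). On that tooth the coordinate
\((w-\theta)/\lambda\) takes the value \(\infty\) at the node. The strict
transform \(\sigma_\theta\) of \(\{w=\theta\}\) is a section meeting the
tooth at \(0\), and the section \(\sigma_\infty=\{w=\infty\}\) meets the
handle. The \emph{comb} of \((z,Z,\varphi)\) is the \(H\)-morphism
\(c\colon\cC_0\to X\) equal to \(z\) on the handle and to \(\varphi\) on
the teeth.

\begin{lemma}\label{lem:comb}
The comb \(c\) has an open neighborhood \(V\) in
\(\operatorname{Hom}_{\A^1}(\cC,X\times\A^1)\) whose members with
\(\lambda\ne0\) are very free, and such that
\[
 (\lambda,\operatorname{ev}_{\sigma_\infty},
  (\operatorname{ev}_{\sigma_\theta})_\theta)\colon
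 V\longrightarrow\A^1\times X\times X^{\deg Z}
\]
is smooth over a splitting field of \(Z\).
\end{lemma}

\begin{proof}
Put \(B=\sigma_\infty+\sum_\theta\sigma_\theta\), a divisor defined over
\(H\). Let \(V\) be the open locus of maps \(h\colon\cC_\lambda\to X\) with
\(H^1(\cC_\lambda,h^*T_X(-B))=0\). Smoothness on \(V\) follows from
\cite[II.1.7]{KollarBook}, and very freeness follows from \(\deg B\geq2\).
The restriction of \(c^*T_X(-B)\) to the handle is a sum of copies of
\(\cO(-1)\). The kernel of this restriction is the sum of the bundles
\(\varphi^*T_X(-2)\) on the teeth. Both have zero first cohomology, so
\(c\in V\).
\end{proof}

Over a henselian field with nontrivial valuation, of any rank, a smooth
morphism induces an open map on rational points.

\begin{lemma}[Koll\'ar]\label{lem:link}
If \(H\) is henselian with nontrivial valuation, then linking is an
equivalence relation on \(X(H)\), and its classes are open.
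\end{lemma}

\begin{proof}
The scheme of very free maps with value \(z\) at \(\infty\) is smooth and
nonempty, so it has a point over a finite separable extension of \(H\). A
primitive element realizes the spectrum of that extension as a subscheme
\(Z\subset\A^1_H\). Apply openness to
\((\lambda,\operatorname{ev}_{\sigma_\infty})\) at the corresponding comb.
This gives a very free \(H\)-morphism with value \(z\) at \(\infty\).
Its composite with \(w\mapsto w+w^{-1}\) links \(z\) to itself.

Symmetry is clear. If \(z\) is linked to \(z'\) and to \(z''\), form the
comb with \(Z=\{0,1\}\) and with these two curves as teeth. Openness gives
a point of \(V(H)\) with \(\lambda\ne0\) and with values \(z',z''\) on
\(\sigma_0,\sigma_1\). This proves transitivity. The classes are open
because two-point evaluation is smooth.
\end{proof}

We next bound the size of these classes from below in a family. Let \(k_0\)
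be a field with a non-archimedean absolute value. If it is nontrivial, fix
\(\pi\in k_0\) with \(0<|\pi|<1\). If it is trivial, put \(\pi=1\). Call an
extension \(H\) of \(k_0\) \emph{admissible} if it carries a henselian
non-archimedean absolute value whose restriction to \(k_0\) is either the
given one or the trivial one. On \(\mathbf P^N(H)\) we use the ultrametric
\[
 \dist(z,z')=\frac{\max_{a,b}|z_az'_b-z_bz'_a|}
                  {\max_a|z_a|\,\max_a|z'_a|}.
\]
Let \(\Delta\in k_0[T_1,\ldots,T_r]\) have coefficients of absolute value
at most one, put \(S=\{\Delta\ne0\}\subset\A^r\), and let
\(\cX\subset\mathbf P^N_S\) be a closed subscheme, smooth over \(S\), with
separably rationally connected fibers of positive dimension.

\begin{lemma}\label{lem:uniform}
There are integers \(m\geq1\) and \(n\geq2\) with the following property.
Let \(H\) be admissible, and let \(s\in S(H)\) satisfy \(|s|\leq1\) and
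\(\delta:=|\pi\Delta(s)|<1\).
\begin{enumerate}
\item[(a)] Two points of \(\cX_s(H)\) at distance at most \(\delta^m\) are
linked over \(H\).
\item[(b)] If \(s'\in S(H)\), \(|s'-s|\leq\delta^n\) and
\(z'\in\cX_{s'}(H)\), then there is \(z\in\cX_s(H)\) with
\(\dist(z,z')\leq\delta^{m+1}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (a) fails for every \(m\). Take a counterexample for each
\(m\), and form their ultraproduct with respect to a nonprincipal
ultrafilter. We obtain a henselian valued field \(H^*\), a point \(s\), a
value \(\delta=|\pi\Delta(s)|<1\), and points \(z,z'\in\cX_s(H^*)\) whose
distance is less than every positive integral power of \(\delta\). Put
\[
 O=\{a\in H^*:\ |a|\leq\delta^{-j}\text{ for some integer }j\geq0\}.
\]
This is a coarsening of the valuation ring, so it is henselian. Its residue
field \(\kappa\) is henselian for the induced valuation. That valuation is
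nontrivial, as one sees from the image of \(\pi\Delta(s)\). The ring \(O\)
contains \(k_0\) by admissibility, and \(\Delta(s)\) is a unit in it. Hence
\(s\in S(O)\), and \(z,z'\) are \(O\)-points of \(\cX\) with the same
reduction \(\bar z\).

By Lemma~\ref{lem:link}, a very free curve over \(\kappa\), say of degree
\(e\), links \(\bar z\) to itself. The scheme of very free maps of degree
\(e\) to the fibers is of finite type and smooth over \(\cX\times_S\cX\).
By Hensel's lemma this curve lifts to one linking \(z\) to \(z'\). By
\L o\'s's theorem, the two points are then linked in some of the chosen
counterexamples. This contradiction proves (a).

Fix \(m\), and suppose that (b) fails for every \(n\). Form \(H^*\) and
\(O\) in the same way. Now \(s,s'\in S(O)\) have the same reduction. By
smoothness, the reduction of \(z'\) lifts to a point \(z\in\cX_s(O)\). The
distance from \(z\) to \(z'\) is less than every positive integral power of
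\(\delta\), in particular less than \(\delta^{m+1}\). \L o\'s's theorem
again gives a contradiction.
\end{proof}

\section{Gluing at a point of type three}\label{sec:glue}

Let \(L\) be a complete non-archimedean field, and let \(E\) be the
completion of \(L(y)\) for an absolute value extending that of \(L\). A
\emph{gluing pair in \(E\)} consists of two Banach \(L\)-algebras
\(R_1,R_2\), with bounded injective homomorphisms to \(E\), such that
\begin{enumerate}
\item each \(R_j\) contains \(L[y]\), and every nonzero element of \(R_j\)
is the product of a polynomial and a unit;
\item \(R_1+R_2=E\).
\end{enumerate}
Put \(F_j=\Frac R_j\). By the first condition, every element of
\(F_1\cap F_2\) has a nonzero polynomial multiple in \(R_1\cap R_2\). Thus
\begin{equation}\label{eq:intersection}
 F_1\cap F_2=\Frac(R_1\cap R_2).
\end{equation}

\begin{lemma}\label{lem:chart}
Let \(V\) be a smooth \(F_j\)-scheme, let \(v\in V(F_j)\), and let
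\(w=(w_1,\ldots,w_l)\) be \'etale coordinates vanishing at \(v\). There are
a nonzero \(g\in R_j\) and an \(E\)-analytic chart
\(\psi\colon(E^l,0)\to(V(E),v)\) such that \(w(\psi(u))=gu\), and such that
\(\psi(u)\in V(F_j)\) for every sufficiently small \(u\in R_j^l\).
\end{lemma}

\begin{proof}
Near \(v\), write \(V\) as an open subscheme of the zero locus of a system
\(P(w,w')\) over \(F_j\), with \(P(0,0)=0\) and with
\(\partial_{w'}P(0,0)\) the identity matrix. Choose a nonzero \(a\in R_j\)
clearing all denominators in \(P\). The system \(a^{-1}P(a^2u,au')\) has
coefficients in \(R_j\), vanishes at the origin, and has identity
derivative in \(u'\) there. The implicit function theorem over \(R_j\)
expresses \(u'\) as a convergent power series in \(u\). The same series
converges over \(E\). Take \(g=a^2\) and \(\psi(u)=(a^2u,au'(u))\).
\end{proof}

\begin{lemma}\label{lem:cousin}
For \(j=1,2\), let \(\beta_j(u,\mu)\) be a convergent power series near the
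origin of \(E^{l_j}\times E\), with values in \(E^q\). Assume that
\(\beta_j(0,0)=0\) and that \(A_j=\partial_u\beta_j(0,0)\) is surjective.
For every \(\varepsilon>0\) and all sufficiently small
\(\mu_1,\mu_2\in E\), there are \(u_j\in R_j^{l_j}\) of norm less than
\(\varepsilon\) with \(\beta_1(u_1,\mu_1)=\beta_2(u_2,\mu_2)\).
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:linear}
 R_1^q+AR_2^q=E^q\qquad\text{for every }A\in\GL_q(E).
\end{equation}
Surjectivity is an open condition on bounded operators between Banach
spaces over \(L\), so \eqref{eq:linear} holds for \(A\) near the identity.
In general, density of \(L(y)\) gives \(A=A'A''\) with \(A'\) near the
identity and \(A''\in\GL_q(L(y))\). Choose a nonzero polynomial \(g\) such
that \(g(A'')^{-1}\) has polynomial entries. Then
\[
 R_1^q+AR_2^q\supset g(R_1^q+A'R_2^q)=E^q.
\]

Applying \eqref{eq:linear} to invertible square submatrices of
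\(A_1\) and \(A_2\), we see that
\[
 \Lambda\colon R_1^{l_1}\oplus R_2^{l_2}\longrightarrow E^q,\qquad
 \Lambda(u_1,u_2)=A_1u_1-A_2u_2,
\]
is surjective. By the open mapping theorem there is \(C>0\) such that each
\(b\in E^q\) has a preimage of norm at most \(C|b|\). Put
\(G(u)=\beta_1(u_1,\mu_1)-\beta_2(u_2,\mu_2)\). On a small ball, and for
small \(\mu_1,\mu_2\), the map \(G-\Lambda\) has Lipschitz constant at most
\(1/(2C)\). If \(\Lambda v=-G(u)\) and \(\|v\|\leq C|G(u)|\), it follows
that \(|G(u+v)|\leq|G(u)|/2\). Start with \(u=0\) and repeat this
correction. All iterates have norm at most \(C|G(0)|\), which tends to zero
with \(\mu_1,\mu_2\). They therefore stay in the ball and converge to a
zero of \(G\).
\end{proof}

\begin{proposition}\label{prop:glue}
Let \(X\) be a smooth projective separably rationally connected variety of
positive dimension over \(F_1\cap F_2\). Suppose that \(z_1\in X(F_1)\) and
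\(z_2\in X(F_2)\) are linked over \(E\). Then there is a point
\(z\in X(F_1\cap F_2)\) that is linked to \(z_j\) over \(F_j\) for
\(j=1,2\).
\end{proposition}

\begin{proof}
\emph{The two combs.}
For a dense subfield \(H\subset E\), let \(H^s\) be its separable algebraic
closure in \(E\). If \(W\) is smooth over \(H^s\), then \(W(H^s)\) is dense
in \(W(E)\). Indeed, an \(E\)-point whose \'etale coordinates lie in \(H\)
is defined over \(H^s\), and these points are dense by the implicit
function theorem.

The common class of \(z_1,z_2\) in \(X(E)\) is open, so it contains a point
\(z_0\) defined over \((F_1\cap F_2)^s\). The scheme of very free maps
linking \(z_j\) to \(z_0\) is smooth over \(F_j^s\) and has an \(E\)-point.
It thus has a point \(\varphi_j\) over a finite separable extension
\(F_j(\theta_j)\subset E\). Let \(Z_j\subset\A^1_{F_j}\) be the closed
point defined by \(\theta_j\), and let \(c_j\) be the comb of
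\((z_j,Z_j,\varphi_j)\). It is defined over \(F_j\). Over \(E\) the section
\(\sigma_{\theta_j}\) is defined, and \(c_j\) takes the value \(z_0\) on
it.

\medskip
\emph{Smoothing the combs so that they meet.}
Let \(V_j\) be the fiber of \(\operatorname{ev}_{\sigma_\infty}\) over
\(z_j\) in the scheme of Lemma~\ref{lem:comb}. It is smooth over
\(\A^1_{F_j}\), and \((\lambda,\operatorname{ev}_{\sigma_{\theta_j}})\) is
smooth on it over \(E\). Choose \'etale coordinates at \(c_j\) whose last
member is \(\lambda\). Let \(\psi_j(u,\mu)\) be the chart of
Lemma~\ref{lem:chart}, with last variable \(\mu\). In an analytic chart of
\(X(E)\) centered at \(z_0\), the maps
\[
 \beta_j(u,\mu)=\operatorname{ev}_{\sigma_{\theta_j}}(\psi_j(u,\mu))
\]
satisfy the hypotheses of Lemma~\ref{lem:cousin}. Apply it with
\(\mu_1=\mu_2\) a small nonzero element of \(L\). The resulting points of
\(V_j\) are defined over \(F_j\) and have \(\lambda\ne0\). They are very
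free morphisms \(h_j\colon\Pone_{F_j}\to X\) with
\[
 h_j(\infty)=z_j,\qquad h_1(\theta_1)=h_2(\theta_2)\in X(E).
\]

\medskip
\emph{Making the meeting point rational.}
Now let \(\psi_j\) be a chart given by Lemma~\ref{lem:chart} at \(h_j\), on
the smooth \(F_j\)-scheme of very free maps with value \(z_j\) at
\(\infty\). In a chart of \(X(E)\) centered at \(h_1(\theta_1)\), put
\[
 \beta_j(u,\mu)=\psi_j(u)(\theta_j+\mu).
\]
The derivative in \(u\) is surjective by very freeness. Since \(L(y)\) is
dense in \(E\), we can apply Lemma~\ref{lem:cousin} with
\(\theta_j+\mu_j\in L(y)\). This gives very free maps \(h'_j\) over \(F_j\)
with \(h'_j(\infty)=z_j\) and
\[
 z:=h'_1(\theta_1+\mu_1)=h'_2(\theta_2+\mu_2).
\]
The ratios of the homogeneous coordinates of \(z\) lie in both \(F_1\) and
\(F_2\). After a translation of the source, \(h'_j\) links \(z_j\) to
\(z\).
\end{proof}

We will use two kinds of gluing pairs. For the first, assume that the
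divisible closure of \(|L^\times|\) is not all of \(\mathbf R_{>0}\). Let
\(\mathbf D\) be a closed Berkovich disc over \(L\) centered at the origin.
It is a compact tree. A point of type three, other than the maximal point
of \(\mathbf D\), separates it into exactly two components. Call a
connected affinoid domain \(U\subset\mathbf D\) a \emph{patch} if it has
more than one point and its topological boundary in \(\mathbf D\) consists
of points of type three. We use the following standard facts
\cite[Proposition~2.2.5 and \S4.2]{BerkovichBook}
\cite[Sections~1--2]{Mehmeti}. The patches give a basis of neighborhoods of
each point. A nonzero element of \(\cO(U)\) has finitely many zeros, all
rigid, and is a polynomial times a unit. If two patches \(U,U'\) meet in a
single point \(\eta\) of type three, their union is a patch, and Tate's
theorem gives an exact sequence
\[
 0\longrightarrow\cO(U\cup U')\longrightarrow\cO(U)\oplus\cO(U')
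 \longrightarrow\mathcal H(\eta)\longrightarrow0.
\]
Thus \(\cO(U),\cO(U')\) is a gluing pair in the completed residue field
\(\mathcal H(\eta)\), with intersection \(\cO(U\cup U')\).

\begin{lemma}\label{lem:cover}
Every open cover of \(\mathbf D\) is refined by a cover by patches
\(U_1,\ldots,U_l\) such that, for \(j\geq2\), the union
\(U_1\cup\cdots\cup U_{j-1}\) is a patch meeting \(U_j\) in a single point
of type three.
\end{lemma}

\begin{proof}
Choose finitely many patches subordinate to the cover whose interiors cover
\(\mathbf D\). Let \(\Sigma\) be the finite set of their boundary points.
Then \(\mathbf D\setminus\Sigma\) has finitely many components. The closure
of each is a patch, and it lies in any of the chosen patches whose interior
meets the component. Each point of \(\Sigma\) belongs to exactly two of
these closures, and their adjacency graph is a tree. Order them so that
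every initial union is connected.
\end{proof}

For the second kind, let \(L=k((x))\). For a Laurent series
\(a=\sum_{j\in\mathbf Z}a_jy^j\) over \(L\), put
\(|a|_\rho=\sup_j|a_j|\rho^j\). For \(0<\rho<1\), let \(B_\rho\) be the
Banach algebra of bounded analytic functions on \(\rho\leq|y|<1\), with
norm \(\max(|a|_\rho,|a|_1)\). For fixed \(a\), this norm tends to
\(|a|_1\) as \(\rho\) tends to one. The geometric series and Newton's
iteration therefore show that
\[
 B^\circ=\Bigl\{a\in\bigcup_{\rho<1}B_\rho:\ |a|_1\leq1\Bigr\}
\]
is a henselian discrete valuation ring with uniformizer \(x\) and residue
field \(k((y))\). In particular a nonzero element of \(B_\rho\) is a unit
in \(B_{\rho'}\) for \(\rho'\) close to one. It has finitely many zeros on
\(\rho\leq|y|\leq\rho'\), so it is a polynomial times a unit.

Suppose that \(\rho\notin|x|^{\mathbf Q}\). Let \(\mathbf D_\rho\) be the
closed disc of radius \(\rho\), and let \(\eta_\rho\) be its maximal point.
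The field \(\mathcal H(\eta_\rho)\) consists of the Laurent series with
\(|a_j|\rho^j\to0\) as \(j\to\pm\infty\). Separating the negative powers of
\(y\) shows that \(\cO(\mathbf D_\rho),B_\rho\) is a gluing pair in this
field, with
\begin{equation}\label{eq:outer}
 \cO(\mathbf D_\rho)\cap B_\rho=k[[x,y]][1/x].
\end{equation}

\section{Polynomial approximation and the proof of
Theorem~\ref{thm:transfer}}\label{sec:proof}

Fix \(t\in S(K)\) and put \(X=\cX_t\). We may assume that \(X\) has
positive dimension. In case (i), let \(R^\circ\) be the unit ball of
\(L\langle y\rangle\). In case (ii), put \(L=k((x))\) and
\(R^\circ=k[[x,y]]\). In both cases \(F=L(y)\).

\medskip
\emph{Normalization.}
The hypothesis of the theorem is preserved by pullback. Writing the
coordinates of \(t\) with a common denominator and adding that denominator
as a parameter, we may assume \(t\in(R^\circ)^r\). After shrinking \(S\),
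we have \(S=\{\Delta\ne0\}\) and \(\cX\subset\mathbf P^N_S\).

In case (i), scale \(\Delta\) so that its coefficients have absolute value
at most one, and choose \(\pi\in L\) with \(0<|\pi|<1\). Let \(k_0\) be a
finitely generated subfield of \(L\) containing \(\pi\), over which
\(\Delta\) and \(\cX\) are defined.

In case (ii), take \(k_0=k\) with the trivial absolute value and \(\pi=1\).
Applying to \(t\) a \(k\)-automorphism \(x\mapsto x+y^e\) of \(k[[x,y]]\),
we may assume that \(x\) does not divide \(\Delta(t)\). Then add a
parameter with value \(y\) and multiply \(\Delta\) by it. This makes
\(\Delta(t)\) divisible by \(y\).

In both cases put \(g=\pi\Delta(t)\), and take \(m,n\) from
Lemma~\ref{lem:uniform}. Let \(\Omega\) be the closed unit disc in case (i)
and the open unit disc in case (ii). At every point of \(\Omega\) we have
\(|t|\leq1\) and \(|g|<1\).

\medskip
\emph{The polynomial point.}
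There is \(t'\in L[y]^r\) with
\begin{equation}\label{eq:congruence}
 t-t'\in g^n(R^\circ)^r.
\end{equation}
In case (ii), take the remainder of \(t\) under Weierstrass division by
\(g^n\). In case (i), write \(g^n\) as the product of a Weierstrass
polynomial \(P\) and a unit of \(L\langle y\rangle\). Divide \(t\) by \(P\)
and replace the quotient by a sufficiently close vector of polynomials.

Since \(n\geq2\), we have \(|\Delta(t')|=|\Delta(t)|\) on \(\Omega\), so
\(t'\in S(F)\). By hypothesis there is a point \(f\in\cX_{t'}(F)\). We
regard it as a morphism \(\Pone_L\to\mathbf P^N_L\). This is the only use
of the hypothesis. In case (i), we may therefore replace \(L\) by the
closure of a countable subfield containing \(k_0\) and the coefficients of
\(t\), \(t'\), \(f\) and the quotient in \eqref{eq:congruence}. The group
\(|L^\times|\) is now countable in both cases.

\medskip
\emph{Local points.}
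We claim that each \(\xi\in\Omega\) has a neighborhood carrying a
meromorphic point \(z\) of \(X\) such that
\begin{equation}\label{eq:close}
 \dist(z(\eta),f(\eta))\leq|g(\eta)|^m
\end{equation}
at every point \(\eta\) of type three in that neighborhood. The local ring
\(\cO_\xi\) is henselian, and its residue field \(\kappa(\xi)\) is a
henselian valued field
\cite[Theorems~2.1.5 and~2.3.3 and \S2.4]{BerkovichEtale}.

Suppose first that \(g(\xi)\ne0\). By \eqref{eq:congruence} and
Lemma~\ref{lem:uniform}(b), the fiber over \(t(\xi)\) has a
\(\kappa(\xi)\)-point within distance \(|g(\xi)|^{m+1}\) of \(f(\xi)\). It
lifts to \(\cO_\xi\) by smoothness. Inequality \eqref{eq:close} is strict
at \(\xi\), so it holds on a neighborhood.

If \(g(\xi)=0\), then \(\xi\) is rigid and \(\cO_\xi\) is a discrete
valuation ring. Apply Lemma~\ref{lem:uniform}(b) to \(H=\Frac\cO_\xi\),
with the absolute value given by order of vanishing. This absolute value is
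trivial on \(k_0\), so \(H\) is admissible. We obtain \(z\in X(H)\) such
that, in primitive coordinates over \(\cO_\xi\), all the minors
\(z_af_b-z_bf_a\) are divisible by \(g^{m+1}\). The quotient of the left
side of \eqref{eq:close} by the right side then tends to zero as \(\eta\)
tends to \(\xi\). This proves the claim.

In case (ii), we also need a point near the boundary of \(\Omega\). Both
\(t\) and \(t'\) belong to \(S(B^\circ)\), because \(x\) does not divide
\(g\). Use a bar for reduction to \(k((y))\), and put
\(e=\ord_y\bar g\geq1\). Lemma~\ref{lem:uniform}(b), applied with the
\(y\)-adic absolute value, gives a point
\(\bar z\in\cX_{\bar t}(k((y)))\) congruent to \(\bar f\) modulo
\(y^{(m+1)e}\). Lift it to \(z_\infty\in\cX_t(B^\circ)\). Normalize
\(z_\infty\) and \(f\) by setting equal to one a coordinate of \(\bar f\)
of least order. Their coordinate differences lie in \(B^\circ\) and have
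reductions in \(y^{(m+1)e}k[[y]]\).

If \(a\in B^\circ\) and \(\bar a\in y^jk[[y]]\), then
\(|a|_\rho\leq\rho^j\) for \(\rho\) close to one. Indeed, the part of \(a\)
of degree less than \(j\) has norm less than one at \(\rho=1\). On the
other hand \(|g|_\rho\geq\rho^e\). We can thus fix
\(\rho\notin|x|^{\mathbf Q}\), close to one, such that
\(z_\infty\in X(\Frac B_\rho)\) and \eqref{eq:close} holds for \(z_\infty\)
at \(\eta_\rho\).

\medskip
\emph{Gluing.}
Let \(\eta\in\Omega\) be of type three. By Lemma~\ref{lem:uniform}(a) and
the ultrametric inequality, the points of \(X(\mathcal H(\eta))\)
satisfying \eqref{eq:close} all lie in one linking class, which we denote
by \(\Gamma_\eta\).

Put \(\mathbf D=\Omega\) in case (i) and \(\mathbf D=\mathbf D_\rho\) in
case (ii). Lemma~\ref{lem:cover} gives patches \(U_1,\ldots,U_l\) covering
\(\mathbf D\) and points \(z_j\in X(\Frac\cO(U_j))\) that lie in
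\(\Gamma_\eta\) at every point \(\eta\in U_j\) of type three. Suppose that
a point with the same property has been constructed on
\(U_1\cup\cdots\cup U_{j-1}\). It is linked to \(z_j\) at the single point
where this union meets \(U_j\). Proposition~\ref{prop:glue} and
\eqref{eq:intersection} give a point over
\(\Frac\cO(U_1\cup\cdots\cup U_j)\). On each of the two patches it is
linked to the previous point over the field of meromorphic functions.
Hence it still lies in \(\Gamma_\eta\) at every point of type three.

By induction we obtain a point of \(X(\Frac\cO(\mathbf D))\). In case (i)
this is the required \(K\)-point. In case (ii) it is linked to \(z_\infty\)
over \(\mathcal H(\eta_\rho)\). Apply Proposition~\ref{prop:glue} once
more, to the pair \(\cO(\mathbf D_\rho),B_\rho\). By
\eqref{eq:intersection} and \eqref{eq:outer}, the result is a point over
\(k((x,y))\). This proves Theorem~\ref{thm:transfer}.

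\section{Rational points and zeros of forms}\label{sec:apps}

\subsection{Affinoid curves over algebraically closed fields}

The Weil restriction of a smooth projective separably rationally connected
variety along a finite separable extension has the same three properties,
since it is geometrically a product of conjugates. Separable rational
connectedness is also open in smooth projective families
\cite[IV.3.11]{KollarBook}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let \(X\) be defined over \(K=\Frac L\langle y\rangle\). It descends
to a variety \(X'\) over a subfield \(k'\subset K\) finitely generated over
\(L\). As \(L\) is perfect, \(k'\) has a separating transcendence basis
\(t=(t_1,\ldots,t_r)\). Spread \(\Res_{k'/L(t)}X'\) out to a smooth
projective family \(\cX\) with separably rationally connected fibers over
a nonempty open \(S\subset\A^r_L\). Every fiber over a point of \(S(L(y))\)
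has a rational point by \cite{GHS,dJS}. Theorem~\ref{thm:transfer} gives a
point of
\[
 \cX_t(K)=X'(k'\otimes_{L(t)}K).
\]
Its image under the multiplication map \(k'\otimes_{L(t)}K\to K\) is a
\(K\)-point of \(X\).

By Noether normalization, \(M\) is a finite extension of \(K\). Weil
restriction proves the assertion for the separable closure \(M_s\) of \(K\)
in \(M\). In characteristic \(p\) we have
\(L\langle y\rangle^p=L\langle y^p\rangle\), so
\([M_s:M_s^p]=[K:K^p]=p\). Thus \(M=M_s^{1/p^e}\) for some \(e\), and a
power of Frobenius identifies the field \(M\) with \(M_s\). The assertion
therefore holds for \(M\).

Hogadi and Xu proved that a field of characteristic zero is \(C_1\) if
every smooth proper rationally connected variety over it has a rational
point \cite[Definition~1.4 and Corollary~1.5]{HX}. By Chow's lemma and
resolution of singularities it is enough to test projective varieties.
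This gives the last assertion.
\end{proof}

\subsection{Forms over Tate algebras and Laurent series fields}

Let \(k\subset F\subset K\) be as in Theorem~\ref{thm:transfer}, and assume
that \(k\) is \(C_i\). Put \(e=i+1\) in case (i) and \(e=i+2\) in case
(ii). The transition theorems of Lang, Nagata and Greenberg
\cite{Lang,Nagata,Greenberg} show that every finite extension of \(F\) is
\(C_e\).

\begin{corollary}\label{cor:forms}
Let \(K'/K\) be a finite separable extension, and let \(\Phi\) be a
nonsingular form over \(K'\) of degree \(d\geq2\) in \(N>d^e\) variables.
If the hypersurface \(\Phi=0\) is separably rationally connected, then
\(\Phi\) has a nontrivial zero over \(K'\). This condition always holds in
characteristic zero, and it holds in characteristic \(p>d\) when
\(N\geq d+2\).
\end{corollary}

\begin{proof}
Write \(K'=K[T]/(G)\) with \(G\) monic and separable. Represent the
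coefficients of \(\Phi\) by polynomials in \(T\) of degree less than
\(\deg G\). The coefficients of these polynomials and of \(G\) give a
\(K\)-point of an affine space over \(k\). Let \(S\) be the open subscheme
on which the monic polynomial is separable and the hypersurface over each
of its roots is smooth and separably rationally connected. The roots form a
finite \'etale cover of \(S\). Let \(\cX\to S\) be the Weil restriction of
the universal hypersurface along this cover. A point of \(S(F)\) determines
finitely many forms over finite extensions of \(F\), and each has a
nontrivial zero. Theorem~\ref{thm:transfer} now applies.

The hypersurface is Fano, so it is rationally connected in characteristic
zero \cite[V.2.13]{KollarBook}. Starr, Tian and Zong proved that a smooth
hypersurface of degree \(d<p\) and Fano index at least two is separably
rationally connected \cite[Theorem~1.7 in the arXiv version]{STZ}.
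\end{proof}

The inequality \(N\geq d+2\) is automatic when \(e\geq2\). For example, a
nonsingular form of degree \(d\) in more than \(d^3\) variables over
\(\mathbf F_q((x,y))\) has a nontrivial zero if the characteristic exceeds
\(d\). By Cohen's structure theorem, the corollary also covers the fraction
field of every two-dimensional complete noetherian local domain whose
residue field is \(C_i\) of characteristic zero.

For diagonal forms over \(\C((x,y))\), the bound \(d^2\) follows from
Weierstrass preparation, as in Choi, Dai, Lam and Reznick \cite{CDLR}. That
argument absorbs the unit factor of each coefficient into a variable, which
cannot be done for a general form. Colliot-Th\'el\`ene, Ojanguren and
Parimala treated quadratic forms over two-dimensional henselian rings
\cite{COP}, and Izquierdo proved a partial result on the Kato--Kuzumaki
conjectures for \(\C((x,y))\) \cite{Izquierdo}. See
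\cite[\S4.7]{Wittenberg} for other questions on rationally connected
varieties over this field.

\begin{corollary}\label{cor:cubic}
If \(k\) has characteristic zero, every cubic form over \(K\) in more than
\(3^e\) variables has a nontrivial zero.
\end{corollary}

\begin{proof}
Let \(Y\) be the cubic hypersurface, which has dimension at least two. If
\(Y\) is geometrically a cone, its vertex is a linear space over \(K\). If
it is not geometrically integral, then either it contains a hyperplane over
\(K\), or it is a union of three conjugate hyperplanes and hence a cone. We
may therefore assume that \(Y\) is geometrically integral and not a cone.
It is then Fano if smooth. Otherwise it is geometrically rational, by
projection from a double point. A projective resolution \(X\to Y\) is thus
rationally connected.

Descend \(X\to Y\) to a finitely generated extension of \(k\), and spread
out a Weil restriction as in the proof of Theorem~\ref{thm:main}. After
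shrinking \(S\), each fiber over \(S(F)\) is a product of Weil restrictions
of resolutions of cubics \(Y'\) over finite extensions \(F'\) of \(F\),
where each \(Y'\) is geometrically integral and not a cone. Since \(F'\) is
\(C_e\), the cubic \(Y'\) has an \(F'\)-point. If that point is singular,
projection from it makes \(Y'\) rational over the infinite field \(F'\). In
either case \(Y'\) has a smooth \(F'\)-point, so its resolution has an
\(F'\)-point by the Lang--Nishimura lemma. Theorem~\ref{thm:transfer} gives
a \(K\)-point of \(X\), and hence of \(Y\).
\end{proof}

For singular forms of degree at least four, the zero supplied by the
\(C_e\) property of \(F\) may lie on a stratum that is not rationally
connected. Outside the case of Theorem~\ref{thm:main}, our argument
therefore does not prove that \(K\) is \(C_e\). It also uses a finite cover
of the disc, and it does not treat the field of meromorphic functions on
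the whole affine line.

\end{document}
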